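\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\age}{age}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
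\newcommand{\cH}{\mathcal H}
\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathbf D}
\newcommand{\N}{\mathbf N}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\wl}{\omega_{\log}}

\begin{document}
\title[Virasoro constraints in all phases and chambers]{Virasoro constraints in all phases and chambers of the gauged linear sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Virasoro constraints for the quasimap invariants of a GIT quotient with a superpotential. They hold in every genus and every stability chamber, with arbitrary insertions at the heavy markings and any number of light markings. We assume nothing about the R-charges, and we need neither semisimplicity nor a unit.

For a smooth complete intersection, the theorem covers the Gromov--Witten theory, all quasimap theories with light markings, and the Landau--Ginzburg phase. The last case includes equations of unequal degrees, for which the phase is not a hybrid model.
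\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Virasoro conjecture}
Eguchi, Hori and Xiong \cite{EHX}, with a modification due to Katz, conjectured that the descendant potential of a smooth projective variety satisfies differential equations $L_m\mathcal D=0$ for $m\ge-1$. The classical cases are the point \cite{Kon}, genus zero \cite{LT}, curves \cite{OP}, and semisimple quantum cohomology \cite{Giv,Tel}. Guo, Zhang and Zhou \cite{GZZ} proved the genus-one equations with ambient insertions for Fano complete intersections, by passing through quasimaps with light markings. Two later preprints go further. One treats complete intersections in all genera \cite{Ope}. The other, by Liu and Wang \cite{LW}, treats all smooth projective varieties.

These results concern stable maps, which form one chamber of one phase of the gauged linear sigma model of Fan, Jarvis and Ruan \cite{FJR}. Outside Gromov--Witten theory, He and Shen \cite{HS} conjectured constraints for finite gauge groups and proved them in several cases. Guo and Zhang \cite{GZ} formulated constraints for cohomological field theories with a vacuum in place of a unit.

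We prove Virasoro constraints in every phase and every chamber. A \emph{model} consists of a reductive group $\Gamma$ with a character $\chi$, a $\Gamma$-scheme $V$ with a stable locus, and a function $W$ of weight $\chi$ with proper critical locus (\S\ref{ss:setup}). Its potential $\mathcal D(\bt,\bs)$ has variables $\bt$ for heavy markings and $\bs$ for light markings. The operators $L_m$ are defined in \eqref{eq:L}. They have the familiar form in $\bt$. The dilaton shift is replaced by a polynomial vector field in $\bs$ of degree at most $m+1$.

\begin{thm}\label{thm:main}
For every model and every stability condition satisfying \textup{(S1)--(S3)} of \S\ref{ss:qmap},
\[
L_m\mathcal D(\bt,\bs)=0\qquad\text{for all }m\ge-1 .
\]
This includes the $\epsilon$-stable quasimaps of \cite{CKM} and the $\epsilon$-stable Landau--Ginzburg quasimaps of \cite{FJR}, in all chambers from $\epsilon=0^+$ to $\epsilon=\infty$ in which they are defined.
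\end{thm}

\begin{cor}\label{cor:ci}
Let $X\subset\mathbb P^{N-1}$ be a smooth complete intersection of degrees $m_1,\dots,m_r\ge2$. The Virasoro constraints hold in all genera, on the full state space, for
\begin{enumerate}
\item the Gromov--Witten theory of $X$;
\item the $\epsilon$-stable quasimap theory of $X$ with heavy and light markings, in every chamber;
\item the Landau--Ginzburg phase of $X$, whether or not the $m_i$ are equal.
\end{enumerate}
\end{cor}

Part (1) contains the main theorem of \cite{GZZ}. Theorem~\ref{thm:main} also contains the theorem of \cite{LW}; see Example~\ref{ex:models}. The new cases we have most in mind are finite $\epsilon$, light markings, and models in which the R-symmetry moves the critical locus. Part (3) with unequal degrees is of the last kind, and there only $\epsilon=0^+$ is available.

\begin{remark}
We define the invariants by one formula for all models. Proposition~\ref{prop:compare} shows that it gives the Behrend--Fantechi invariants when $W=0$, and the cosection localized invariants of \cite{FJR} for narrow insertions. For broad insertions it gives the Chern character formula of matrix factorization theories \cite{PV,CFGKS,FK} whenever the moduli space has a global Koszul presentation. Favero and Kim \cite{FK} also allow presentations that exist only up to homotopy. We have not compared broad invariants in that generality.
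\end{remark}

\subsection{The strategy}
Each coefficient of $L_m\mathcal D/\mathcal D$ is an integral over the universal curve plus a sum over nodes. We show that together they are the trace of a coherent cohomology class which vanishes. For stable maps and $m=2$ this is the plan of Liu and Wang \cite{LW}. The form \eqref{eq:star} of the identity, the use of a line bundle $R$ recording the degrees of the insertions, and the passage to deformations of the pair $(C,R)$ are found in their paper. So is the description of virtual integration by a cofactor map, which \S\ref{ss:int} generalizes. We use none of their results as input.

The proof has three ingredients.

First, let $q,q'$ be infinitesimally close points of a curve $C$, and put $N=\cO(q'-q)$. A first-order operator $\xi\partial+a$ on $R$ defines a parallel transport $\sigma$ from $q$ to $q'$ wherever $\xi\ne0$. The expression $\xi(q)^m\sigma$ is polynomial up to order $m$ in $q'-q$, and has a simple pole along $\xi=0$ in order $m+1$. The residue theorem then gives a relation in the Hodge cohomology of the stack of pairs $(C,R)$, twisted by $N$. This works for all $m$ at once. It is in the spirit of Bott's residue formula and of Beilinson--Schechtman \cite{BS}.

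Second, we twist the moduli problem itself. We replace the condition $f^*\chi\cong\wl$ by $f^*\chi\cong\wl\otimes N^{-1}$. The cotangent complex can be twisted at the same time in such a way that $dW$ still defines a cosection.

Third, we express localized virtual integration as evaluation of a distribution at the cosection. This makes sense for the twisted complex, which is no longer a cotangent complex.

\subsection{Plan of the paper}
Section~\ref{sec:inv} defines the invariants and the operators. Section~\ref{sec:res} proves the residue formula, which involves only curves. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Appendix~\ref{app} compares our integrals with the usual virtual classes.

\smallskip
\noindent\textbf{Conventions.} We work over $\mathbb C$. Moduli stacks, pullbacks and symmetric powers are derived. Determinants are graded, so that Grothendieck traces are compatible with composition; see \cite{GR} for duality. We use traces only on cohomology with proper supports. Chern classes lie in Hodge cohomology $H^p(\Lambda^pL)=H^0(\Sym^p(L[1]))$, where $L$ is the cotangent complex. They are normalized by $\int_{\mathbb P^1}c_1(\cO(1))=1$.

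\section{Quasimap invariants with a superpotential}\label{sec:inv}

\subsection{The setup}\label{ss:setup}
A \emph{model} consists of the following data.
\begin{enumerate}
\item A reductive group $\Gamma$ and a surjective character $\chi$, with kernel $G$.
\item An invariant locally closed subscheme $V$ of a representation $V_0$ of $\Gamma$. We assume that $V$ is a pure-dimensional local complete intersection whose canonical bundle is given by a character.
\item A smooth invariant open set $V^s\subset V$ such that $Y=[V^s/G]$ is a separated Deligne--Mumford stack. Put $d=\dim Y$.
\item A function $W$ on $V$ of weight $\chi$ whose critical locus in $Y$ is proper.
\end{enumerate}
Put $\cY=[V/\Gamma]$. Let $\mathbb T$ be the tangent complex of $\chi:\cY\to B\Gm$. Its determinant is a character $K$. The state space for light markings is $\mathcal A=H^*(B\Gamma,\mathbb C)$, graded by complex degree. It contains $z=c_1(\chi)$ and $c=c_1(K)$.

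For $h\in G$ of finite order let $\cY_h=[(V^s)^h/(Z_\Gamma(h)/\langle h\rangle)]$, and let $Y_h$ be its fibre over $B\Gm$. The $Y_h$ form the rigidified inertia stack of $Y$. We treat their connected components separately. Put
\[
\cH^p_h=\mathbb H^*\Big(\cY_h,\ \big(\Lambda^\bullet(\Omega_{\cY_h/B\Gm}\otimes\chi),\,dW\wedge\big)\otimes\chi^{-p}\Big).
\]
Then $\bigoplus_p\cH^p_h=\mathbb H^*(Y_h,(\Omega^\bullet,dW\wedge))$. The state space $\cH$ for heavy markings is the sum of these spaces over conjugacy classes. Its parity is the cohomological degree. Let $\mu$ act on $\cH^p_h$ by $p+\age(h)-d/2$, and let $\rho$ be multiplication by $c_1(T_Y)$.

The element $-1\in\Gamma/G$ gives a map $Y_h\to Y_{h^{-1}}$ which changes the sign of $W$. Since $W\boxplus W$ vanishes on its graph, the top exterior power of the conormal bundle defines a cycle class $[\text{graph}_h]\in\cH\otimes\cH$. Write
\[
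\Delta=\sum_h\operatorname{ord}(h)\,[\text{graph}_h]=\sum_a\phi_a\otimes\phi^a,\qquad \mu\phi_a=\mu_a\phi_a .
\]

\subsection{Quasimaps with light markings}\label{ss:qmap}
Let $\cC$ be a balanced twisted curve of genus $g$ with coarse curve $C$. It has $n$ heavy markings $x_i$, which are gerbes. It also has $k$ light markings $y_j$, which are smooth points different from the $x_i$ and may coincide. Put $\wl=\omega_C(\sum x_i)$.

A \emph{quasimap} is a representable map $f:\cC\to\cY$ with an isomorphism $f^*\chi\cong\wl$. We require that nodes, heavy markings and generic points map to $[V^s/\Gamma]$. Its class $\beta$ records the degrees of line bundles from $\cY$. Residues trivialize $\wl$ at $x_i$, so there are evaluation maps $\ev_i$ to the $Y_h$. The class $\psi_i$ is that of the cotangent line of $C$. Classes in $\mathcal A$ are pulled back at the light markings, where $z$ becomes the $\psi$-class.

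A \emph{stability condition} is a choice of open substacks $M_{g,n|k,\beta}$ of the derived stacks of quasimaps, with the following properties.
\begin{itemize}
\item[(S1)] Each is a separated Deligne--Mumford stack of finite type. The maps into the closure of the critical locus of $W|_{V^s}$ form a proper substack. For some character $\vartheta$ and integer $l$, the bundle $f^*\vartheta\otimes\cO(l\sum y_j)$ is ample on all its curves.
\item[(S2)] A nodal quasimap is stable if and only if its normalization at a node is stable, with the two new markings taken to be heavy.
\item[(S3)] Stability depends on the light markings only through the set $\{y_j\}$. The stack $M_{g,n|k+1,\beta}$ is the universal twisted curve over $M_{g,n|k,\beta}$, by contraction of a constant component. The only exceptions are $M_{0,2|0,0}$ and $M_{1,0|0,0}$, which are empty.
\end{itemize}
These stacks are quasi-smooth, because $V$ is a local complete intersection and generic points map to its smooth locus.

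The standard examples are the $\epsilon$-stability conditions, with $\epsilon$ off the walls and light markings of weight $0^+$ as in \cite{CK}. For these, (S2), (S3) and the ampleness follow from the definition. The rest of (S1) is the following known theorem. The $\epsilon$-stable quasimaps form a separated Deligne--Mumford stack of finite type, and those landing in a closed invariant subscheme with proper quotient form a proper stack. See \cite{CKM,CCK} for affine $V$ with trivial R-symmetry, and \cite[Theorem 1.1.1 and \S5]{FJR} for $V=V_0$. In \cite{FJR} the case $\epsilon>0$ requires a good lift of the GIT character to $\Gamma$, and the case $\epsilon=0^+$ does not.

\begin{example}\label{ex:models}
In (a) and (b) take $W=0$ and $\Gamma=G\times\Gm$, with the second factor acting trivially.

(a) Let $X$ be smooth and projective. Write $K_X$ as the ratio of two very ample line bundles, and let $V$ be the associated torsor under $G=\Gm^2$. Stable maps form a stability condition.

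(b) Let $X=\{f_1=\dots=f_r=0\}$ be as in Corollary~\ref{cor:ci}. Taking $V$ to be its affine cone gives the quasimaps used in \cite{GZZ}.

(c) For the same $X$, let $\Gamma=\Gm^2$ act on $V=\mathbb C^N\times\mathbb C^r$ with weights $(1,0)$ on $x$ and $(-m_i,1)$ on $p_i$. Let $\chi=(0,1)$, $W=\sum p_if_i(x)$ and $V^s=\{p\ne0\}$. This is the Landau--Ginzburg phase. Its critical locus is supported on $\mathbb P(m_1,\dots,m_r)$, on which $\Gamma/G$ acts nontrivially unless all $m_i$ are equal.
\end{example}

Thus Corollary~\ref{cor:ci} is a special case of Theorem~\ref{thm:main}.

\subsection{Integration}\label{ss:int}
Let $M$ be a derived Deligne--Mumford stack. Call a complex $L$ \emph{admissible} if it is perfect of Tor-amplitude $[-1,0]$, and put $\Det L=(\det L)[-\operatorname{rk}L]$. For $s:\cO\to L$, let $\mathcal Z(L,s)\to M$ be the derived zero locus. Its sections are the null-homotopies of $s$. If $L=[B^\vee\xrightarrow{\partial}F]$, it is the zero locus of $s-\partial p$ on the total space of $B^\vee$, where $p$ is the tautological section. So it is affine and quasi-smooth over $M$, with relative dualizing complex $\Det L$.

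For a closed subset $\Sigma\subset\mathcal Z(L,s)$ finite over $M$, let $\Dist_\Sigma(L,s)$ be the direct image on $M$ of $R\Gamma_\Sigma(\Det L)$. We omit $\Sigma$ when it is clear. Duality gives
\begin{equation}\label{eq:dist}
\Dist(F,s)=(\Lambda^\bullet F,s\wedge)\ \text{ for a bundle }F,\qquad \Dist_0(L,0)=\Sym(L[-1]).
\end{equation}
There are three operations.
\begin{itemize}
\item A map $g:(L,s)\to(L',s')$ gives a push-forward $g_*$, by the trace. For the addition map $L\oplus L\to L$ this is a product. In \eqref{eq:dist} these are the usual functoriality and product.
\item Suppose the fibre of $g$ is a vector bundle $\cK$. Then $\mathcal Z(L,s)$ is the zero locus of a section of $\cK$ on $\mathcal Z(L',s')$. Restriction gives $g^*:\Dist(L',s')\otimes\Det\cK\to\Dist(L,s)$.
\item Restriction to a null-homotopy $b$ gives $b^*:\Dist_\Sigma(L,s)\to R\Gamma_{b^{-1}\Sigma}(\Det L)$.
\end{itemize}
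All three commute with base change in $M$.

\begin{lemma}\label{lem:gysin}
Suppose that the fibre of $g$ is a vector bundle $\cK$.
\begin{enumerate}
\item We have $b^*(g^*y\cdot\gamma)=(gb)^*(y\cdot g_*\gamma)$.
\item The map $g^*$ commutes with push-forward along maps of triangles that are the identity on $\cK$.
\item If $L=\cK$, then $g^*$ is the inclusion of the top term of $(\Lambda^\bullet\cK,s\wedge)$. On symmetric algebras, $g^*$ is obtained from this case by extension of scalars along $\Sym(\cK[-1])\to\Sym(L[-1])$.
\end{enumerate}
\end{lemma}
\begin{proof}
The relevant squares of zero loci are cartesian. Base change for the trace gives (2) and the formula $g^*y\cdot\gamma=g^*(y\cdot g_*\gamma)$. Since $b^*g^*=(gb)^*$, this proves (1). The first statement of (3) is the definition. The second follows from (2) and the linearity just proved.
\end{proof}

Now let $M=M_{g,n|k,\beta}$. The section $f^*W$ of $\wl$ has residues $\ev_i^*W$. The residue theorem therefore gives a null-homotopy $\varpi$ of the function $\sum\ev_i^*W$. Its differential $d\varpi$ is a null-homotopy of the section $s=\sum\ev_i^*dW$ of $L_M$. Consider an insertion
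\begin{equation}\label{eq:ins}
\gamma=\prod_i\psi_i^{k_i}\ev_i^*\gamma_i\cdot\prod_j\eta_j(y_j),\qquad \mu\gamma_i=\mu_i\gamma_i,\quad \eta_j\in\mathcal A\text{ of degree }p_j .
\end{equation}
By \eqref{eq:dist} it defines a class in $\Dist_\Sigma(L_M,s)$, where $\Sigma$ is the image of $\mathcal Z(\bigoplus\ev_i^*\Omega,s)$. At a point of $(d\varpi)^{-1}\Sigma$ the section $f^*dW$ vanishes. So this set is proper by (S1), and we define
\[
\langle\gamma_1z^{k_1},\dots\mid\eta_1,\dots\rangle_{g,n|k,\beta}=\int_M\gamma:=\operatorname{tr}\big((d\varpi)^*\gamma\big).
\]
The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:compare}
The stack $M$ is closed in a Deligne--Mumford stack $U$, smooth over the stack of curves, to which the $\Gamma$-bundle and the maps $\ev_i$ extend.
\begin{enumerate}
\item There is a class $\Th$ with proper support in the cohomology of $(\Omega_U^\bullet,-\sum\ev_i^*dW\wedge)$ such that $\int_M\gamma=\int_U\gamma\cdot\Th$. It depends only on $(M\subset U,\varpi)$, and commutes with pullback along maps of smooth stacks $U'\to U$.
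\item If $W$ vanishes on the sectors of all heavy markings, then $\int_M$ is integration over the cosection localized virtual class \cite{KL}. If $W=0$, it is integration over the class of \cite{BF}.
\item Suppose that $M$ is the zero locus of a section of a bundle $B$ on $U$, and that $\varpi$ is given by a section of $B^\vee$. Then $\Th$ is $\operatorname{td}(B)$ times the localized Chern character of the resulting Koszul factorization.
\end{enumerate}
\end{proposition}

\subsection{The Virasoro operators}
For $\bt\in\cH[z]$ and $\bs\in\mathcal A$, with the usual sign rule for odd variables, put
\[
\mathcal D(\bt,\bs)=\exp\sum_{g,n,k,\beta}\frac{\hbar^{2g-2}Q^\beta}{n!\,k!}\langle\bt,\dots,\bt\mid\bs,\dots,\bs\rangle_{g,n|k,\beta}.
\]
Define
\[
\theta=z\partial_z+\mu+\tfrac12+\rho/z\ \text{ on }\cH[z^{\pm1}],\qquad
\theta=\deg+\tfrac{1-d}2+c/z\ \text{ on }\mathcal A[z^{-1}].
\]
On both spaces put $\ell_m=z^m\theta(\theta+1)\cdots(\theta+m)$. Since $[\theta,z]=z$, these operators satisfy the Witt relations. On the light variables we let them act linearly on $ze^{-\bs/z}$, that is, by the vector fields
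\[
v_m(\bs)=-e^{\bs/z}\,\ell_m\big(ze^{-\bs/z}\big).
\]
This change of variables is suggested by the wall-crossing formula of \cite{GZZ}. Put $\Pi_m(x)=\prod_{\nu=0}^m\big(x+(\tfrac{3-d}2+\nu)z\big)$. The derivative of $v_m$ at $0$ in the directions $\eta_j$, $j\in J$, is
\begin{equation}\label{eq:v}
v_m(\eta_J)=-z^{-|J|}\prod_{j\in J}\eta_j\ \sum_{I\subset J}(-1)^{|I|}\,\Pi_m\Big(c+\sum_{j\in I}(p_j-1)z\Big).
\end{equation}
This finite difference lies in $\mathcal A$, and it vanishes for $|J|>m+1$.

Define $P_{m,j}$ by $\prod_{\nu=0}^m(x+y+\nu)=\sum_jP_{m,j}(x)y^j$, and put
\[
\mathsf W_m=\sum_a\sum_{i+j+l=m-1}(-1)^lP_{m,j}\big(\mu_a-l-\tfrac12\big)\ \rho^j\phi_az^i\otimes\phi^az^l .
\]
Write $\partial$ for directional derivatives. The Virasoro operators are
\begin{equation}\label{eq:L}
L_m=\partial_{v_m(\bs)}+\partial_{[\ell_m\bt]_+}-\frac{\hbar^2}2\partial^2_{\mathsf W_m}
+\frac1{2\hbar^2}\langle\bt,\bt\mid\Pi_m(c)\rangle_{0,2|1,0}+\langle\ \mid\Pi_m(c)\rangle_{1,0|1,0}.
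\end{equation}
The last two terms come from constant maps, and the last is zero unless $m=0$. For stable maps to $X$ they are $\frac1{2\hbar^2}\int_X\rho^{m+1}t_0\cdot t_0$ and the usual constant in $L_0$. In that theory a single light marking is the same as a heavy one, and $v_m(0)=-\ell_m(z)$. So at $\bs=0$ the equation $L_m\mathcal D=0$ is the usual Virasoro constraint.

\section{A residue formula on the universal curve}\label{sec:res}

\subsection{Notation and basic properties}
Fix $m\ge0$. Let $S$ be the smooth stack of pairs $(\cC,R)$, where $\cC$ is an unmarked curve twisted only at its nodes, and $R$ is a formal root, of a fixed order, of a line bundle on the coarse curve. Let $\pi:C\to S$ be the coarse universal curve, $\omega$ its dualizing sheaf, and $Z\subset C$ the reduced locus of nodes. Near a node of order $r$ the curve is $z_+z_-=\tau^r$, with $\tau$ a coordinate on $S$. By a \emph{coordinate} $\zeta$ we mean a relative coordinate at a smooth point, or $\log z_+$ at a node. Primes on functions denote $\partial_\zeta$.

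Let $\T$ be the $(m+1)$-st infinitesimal neighbourhood of the logarithmic diagonal of $C/S$. It parametrizes pairs $(q,q')$, and locally
\[
\cO_\T=\cO_C[\delta]/(\delta^{m+2}),\qquad\delta=\zeta(q')-\zeta(q).
\]
At a node put $t=\exp\delta=z_+(q')/z_+(q)$. The stack $\T$ is Cohen--Macaulay, and the locus $Z_\T$ where $q$ is a node has codimension two.

On $\T\times_SC$ there is a line bundle $N=\cO(q'-q)$. Near $q$ it is generated by
\[
e=\frac{\zeta-\zeta(q)}{\zeta-\zeta(q')},\qquad\text{or at a node by}\quad
e=\frac{z_+-z_+(q)}{z_+-z_+(q')}=t^{-1}\frac{z_--z_-(q)}{z_--z_-(q')} .
\]
For a line bundle $F$ write $F_{q'/q}=F|_{q'}\otimes F|_q^{-1}$. It is trivialized along $C\subset\T$, so it has canonical rational powers. Put
\[
\cB=(R\otimes N)_{q'/q}\otimes\omega_{\T/S}.
\]
The trace of $C\subset\T$ gives an inclusion $\omega\subset\cB$.

Let $\mathrm{diag}$ be the diagonal divisor. Off the nodes we have
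\begin{equation}\label{eq:Nq}
N|_q=\omega_q(\mathrm{diag}),\quad N|_{q'}=\omega_{q'}^{-1}(-\mathrm{diag}),\quad\omega_{\T/S}=\omega_q\otimes\omega_{q'}((m+2)\,\mathrm{diag}).
\end{equation}
Hence $R_{q'/q}\otimes(\omega^{-1}\otimes N)|_q^{\otimes m}\cong\cB$. For a frame $e_R$ of $R$, we fix the sign of this isomorphism by
\begin{equation}\label{eq:frame}
(e_R)_{q'/q}\otimes(\partial_\zeta\otimes e)^m\longmapsto(e_Re)_{q'/q}\,\frac{d\zeta(q)\,d\zeta(q')}{\delta^{m+2}} .
\end{equation}
It extends across $Z_\T$. Applying \eqref{eq:frame} to the ordinary coordinate $z_+$, we find that for $\zeta=\log z_+$ the left side maps to
\begin{equation}\label{eq:nodeframe}
(e_Re)_{q'/q}\ d\zeta\,\frac{dt}{(t-1)^{m+2}} .
\end{equation}

Let $\mathrm{At}$ be the rank two bundle of first-order operators on $R$ with symbol in $\omega^{-1}$. In the frames above, a section of $\mathrm{At}\otimes N$ is $(\xi\partial_\zeta+a)\otimes e$. At a node the element $\partial_\zeta$ of the fibre of $\mathrm{At}$ does not depend on $e_R$. Evaluating on it and taking the residue gives an exact sequence
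\begin{equation}\label{eq:E}
0\to\cE\to\cE^{\log}=\mathrm{At}^\vee\otimes\omega\otimes N^{-1}\to N^{-1}|_{\T\times_SZ}\to0 .
\end{equation}
Here $\cE$ is the direct image of $L_{\cC/B\Gm}\otimes\omega\otimes N^{-1}$, for the map to $B\Gm$ given by a power of $R$. With $\pi$ also denoting the projection to $\T$, put
\[
A=R\pi_*\cE[1],\qquad\D=R\pi_*R\Gamma_q(\cE)[1]\longrightarrow A .
\]
Along $C\subset\T$ we have $A=\pi^*L_S[1]$. Off $Z_\T$, local duality identifies $\D$ with the free module on the functionals $\xi,\xi',\dots,a,a',\dots$, evaluated at $q$.

\subsection{Contribution of a node}\label{ss:node}
Let $m\ge1$. We work near $Z_\T$ and use only the node close to $q$. On the divisor $\tau=0$, the sheaf $\cE$ acquires a torsion subsheaf at that node. It is a line bundle $\cK$ on the divisor. Let $\cE'$ be the quotient, and define $A'$ and $\D'$ from it. Then $A'=\cofib(\cK[1]\to A|_{\tau=0})$.

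The sheaf $\cE'$ contains the direct image of $\cE^{\log}(-x_+-x_-)$ from the normalization, where $x_\pm$ are the preimages of the node. So we have sections $\xi_+,\xi_-,a$ of $A'$, given by the values at $x_\pm$ of the coefficients of $(\xi_\pm z_\pm\partial_{z_\pm}+a)\otimes e$.

The boundary map of \eqref{eq:E} is a map $u:\cO/\tau\to A$. We choose its sign so that its image in $A'$ is $\xi_++\xi_-$. It makes $\Sym A$ an algebra over $\Sym(\cO/\tau)=\cO[u]/(\tau u)$. Extend scalars in the sequence
\[
0\to(\cO/\tau)[u]\xrightarrow{\ u\ }\cO[u]/(\tau u)\to\cO\to0 .
\]
This gives a triangle
\begin{equation}\label{eq:gys}
\Sym^{m-1}A'\xrightarrow{\ \Gys\ }\Sym^mA\longrightarrow\Sym^m\cofib(u).
\end{equation}
Intrinsically, the source of $\Gys$ is twisted by the fibre of $N^{-1}$ at the node. Here we have trivialized it by $e$. We write $i_*$ for the trace of the nodal section of the curve over $\tau=0$.

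\begin{lemma}\label{lem:node}
The complex $R\Gamma_{Z_\T}(\Sym^m\D)$ lies in degrees $\ge1$. Let $\Psi$ be a polynomial of degree $m$ in $\xi,a$ and their derivatives for $\zeta=\log z_+$, with regular coefficients. Let $\Psi_0(\xi,a)$ be obtained by restricting the coefficients to $Z_\T$ and dropping all derivatives. Then the polar part of $\Psi\,d\zeta$ along $Z_\T$, mapped to $\Sym^mA$, is
\[
i_*\Gys\Big(\frac{\Psi_0(\xi_+,a)-\Psi_0(-\xi_-,a)}{\xi_++\xi_-}\Big).
\]
The equality already holds in the sheaf $\underline H^1_{Z_\T}(\Sym^m\D\otimes\omega)$.
\end{lemma}
\begin{proof}
After applying $R\Gamma_{Z_\T}$ we may replace supports at $q$ by supports at the node. Let $\N,\N',\N^{\log}$ be the complexes so obtained from $\cE,\cE',\cE^{\log}$. The triangle \eqref{eq:gys} exists for them, with third term $\Sym^m\N^{\log}$.

The curves are flat and Cohen--Macaulay, so $\N^{\log}$ has Tor-amplitude $\ge0$. The same holds for its symmetric powers. As $Z_\T$ has depth two, $R\Gamma_{Z_\T}\Sym^m\N^{\log}$ lies in degrees $\ge2$. The sheaf $\N'$ is free over $\cO/\tau$, and $\xi_++\xi_-$ is part of a basis. The first claim follows. Moreover
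\[
\underline H^1_{Z_\T}(\Sym^{m-1}\N')\xrightarrow[\ \sim\ ]{\Gys}\underline H^1_{Z_\T}(\Sym^m\N)\longrightarrow\underline H^1_{Z_\T}(\Sym^m\N')
\]
is multiplication by $\xi_++\xi_-$. So the second arrow is injective, and we may compute on $\tau=0$.

There $q$ moves on one of two branches. On each branch $\Psi$ extends to a section of $\Sym^m\D'$, since it is a polynomial in jets on the normalization. Logarithmic derivatives vanish at $x_\pm$, and $\partial_\zeta=-z_-\partial_{z_-}$ on the second branch. So the two values are $\Psi_0(\xi_+,a)$ and $\Psi_0(-\xi_-,a)$. By the normalization sequence, the polar part is $i_*$ of their difference.
\end{proof}

\subsection{The class of a simple pole}
Put $P=\prod_{\nu=0}^m(a+\nu\xi')$. Modulo $\xi$, the functionals $a$ and $\xi'$ are the weights of $\xi\partial_\zeta+a$ on $R|_q$ and on $\omega|_q$. So $P$ is independent of choices modulo $\xi$.

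\begin{lemma}\label{lem:kappa}
There is a class $[P/\xi]\in H^1(C,\Sym^m\D\otimes\omega)$ with the following properties.
\begin{enumerate}
\item Each choice of $\zeta$ and $e_R$, including at a node, trivializes it locally. Off the nodes, two such trivializations differ by the difference of the expressions $P\,d\zeta/\xi$.
\item Its trace in $H^0(S,\Sym^m(L_S[1]))$ pulls back, on any smooth Deligne--Mumford stack over $S$, to $-\pi_*\prod_{\nu=0}^m\big(c_1(R)+\nu c_1(\omega)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Here $N$ is trivial. It suffices to treat untwisted curves and pull back, so we may assume that $C$ is smooth over $\mathbb C$. Put $\Omega=\Omega_{C/S}$. The trace of the diagonal gives a map $\cE\otimes\omega^{-1}\to\D$. The composite $\Omega\to\D\to\pi^*L_S[1]$ is the Kodaira--Spencer map, and off the nodes $d\zeta$ maps to $\xi$. Thus $\overline\D=\cofib(\Omega\to\D)$ maps to $L_C[1]$.

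Both $a$ and $\xi'$ extend locally to sections of $\D$ at a node. Indeed $a$ comes from a section of $\cE\otimes\omega^{-1}$. The functional $\xi'$ is the polar part of
\[
\frac{z_+\,z_+(q)}{(z_+-z_+(q))^2}\,d\zeta^2=\frac{z_-\,z_-(q)}{(z_--z_-(q))^2}\,d\zeta^2 ,
\]
which is a section of $\cE$ away from $q$.

These local sections glue in $\overline\D$, because $\overline\D$ has no local cohomology along $Z$ in degrees $\le0$. To see this, note that $\underline H^1_Z(\Omega)$ is a line bundle on $Z$ generated by $d\zeta$. By the proof of Lemma~\ref{lem:node} with $\Psi=\xi$, it injects into $\underline H^1_Z(\D)$. The images of $a$ and $\xi'$ in $H^1(C,L_C)$ are $c_1(R)$ and $c_1(\omega)$. Off $Z$ this is their description as weights, and $H^1_Z(C,L_C)=0$.

The complex $\Omega$ is admissible with determinant $\omega$. The trace of the zero section of $\operatorname{Spec}\Sym\Omega$ is a map of graded modules $\cO\to\Sym\Omega\otimes\omega[1]$ which lowers the degree by one. Extending scalars to $\Sym\D$ gives
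\[
\Sym^{m+1}\overline\D\longrightarrow\Sym^m\D\otimes\omega[1].
\]
Let $[P/\xi]$ be the image of $P$. This map is canonically null on $\Sym^{m+1}\D$, since $\Sym\Omega$ has no part of degree $-1$. Off the nodes it is the connecting map for multiplication by $\xi$. This proves (1).

Apply the same construction to $\pi^*L_S[1]$ in place of $\D$, and pull back to a smooth Deligne--Mumford stack $U$. We get a map $\Lambda^{m+1}L_{C_U}\to\pi^*\Omega^m_U\otimes\omega$. Its source is connective and its target is locally free, so it is determined off the nodes. There it is, up to sign, the map defining integration along the fibres.

We normalize the trace of a polar part to be the sum of its residues. The sign can then be read off from a curve with a $\Gm$-action. The residue at a fixed point is $P/\xi'$, while the tangent weight in Bott's formula is $-\xi'$. This proves (2).
\end{proof}

\subsection{The residue formula}

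\begin{proposition}\label{prop:res}
In $H^1(\T,\Sym^mA\otimes\cB)$ we have $[P/\xi]+i_*\Gys(y)=0$, where
\begin{equation}\label{eq:y}
y=(-1)^{m+1}(m+1)!\sum_{i+j+l=m-1}\xi_+^i(-\xi_-)^l\,\frac{(-a\log t)^j}{j!}\cdot(e_Re)_{q'/q}\,\frac{dt}{(t-1)^{m+2}} .
\end{equation}
\end{proposition}
\begin{proof}
A germ of a section of $\mathrm{At}\otimes N$ with $\xi(q)\ne0$ spans a line in $\mathrm{At}$, hence defines a connection on $R$. Let $\sigma\in R_{q'/q}$ be its parallel transport. Then
\[
\Xi=(-1)^{m+1}(m+1)!\ \xi(q)^m\,\sigma
\]
is a homogeneous function of degree $m$ of the germ. By \eqref{eq:frame} it takes values in $\cB$, and it is independent of all choices.

In a frame, $\sigma$ solves $\xi\sigma'+a\sigma=0$. So
\[
\xi^m\sigma=\sum_{i=0}^{m+1}\xi^{m-i}\sigma_i\frac{\delta^i}{i!},\qquad\sigma_0=1,\quad\sigma_{i+1}=\xi\sigma_i'-(a+i\xi')\sigma_i .
\]
Each $\sigma_i$ is a differential polynomial of degree $i$, and $\sigma_{m+1}\equiv(-1)^{m+1}P$ modulo $\xi$. Only the last term of the sum has a pole, and it lies in $\omega\subset\cB$. Hence $\Psi=\Xi-P\,d\zeta/\xi$ is polynomial.

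By Lemma~\ref{lem:kappa}(1), the sections $\Psi$ trivialize the image of $[P/\xi]$ away from $Z_\T$. It follows that $[P/\xi]$ plus the polar part of $\Psi$ along $Z_\T$ is zero. For $m=0$ there is no polar part. For $m\ge1$, Lemma~\ref{lem:node} shows that the polar part is a section of a sheaf, so it can be computed locally. When derivatives are dropped, $\sigma$ becomes $t^{-a/\xi}$. Thus
\[
\Psi_0(\xi,a)=(-1)^{m+1}(m+1)!\sum_{j=0}^m\xi^{m-j}\frac{(-a\log t)^j}{j!}
\]
in the frame \eqref{eq:nodeframe}. Lemma~\ref{lem:node} now gives \eqref{eq:y}.
\end{proof}

\section{Virasoro constraints for quasimaps}\label{sec:proof}

Fix $M=M_{g,n|k,\beta}$ and an insertion $\gamma$ as in \eqref{eq:ins}, with each $\gamma_i$ in a single sector. Define a $\mathbb Q$-line bundle on the coarse curve by
\begin{equation}\label{eq:R}
R=f^*\big(K\otimes\chi^{(3-d)/2}\big)\otimes\cO\Big(-\sum_i(k_i+\mu_i+\tfrac12)x_i-\sum_j(p_j-1)y_j\Big).
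\end{equation}
Let $\widetilde M$ be the moduli space of stable quasimaps obtained by cutting one node, with the new heavy markings $x_+,x_-$ ordered and unconstrained. It is the union of $M_{g-1,n+2|k,\beta}$ and of the products over all ordered splittings. Theorem~\ref{thm:main} will follow from the next statement.

\begin{theorem}\label{thm:star}
For every $m\ge0$,
\begin{equation}\label{eq:star}
\int_M\gamma\cdot\pi_*\prod_{\nu=0}^m\big(c_1(R)+\nu c_1(\omega)\big)+\frac12\int_{\widetilde M}\gamma\cdot\mathsf W_m=0 .
\end{equation}
\end{theorem}

\subsection{The twisted moduli space}
Let $\mathfrak M$ be the stack of marked twisted curves. The constructions of $\T$ and $N$ make sense over $\mathfrak M$. Let $M_\T$ be the derived stack of tuples $(\cC,q,q',f)$ with an isomorphism
\[
H:=f^*\chi\cong\wl\otimes N^{-1}
\]
whose restriction to $q'=q$ lies in $M$. It is a nilpotent thickening of the coarse universal curve of $M$. It is quasi-smooth over $\T$, with relative tangent complex $R\pi_*f^*\mathbb T$. Formula \eqref{eq:R} defines $R$ on its curves, and hence a map from $M_\T$ to the stack $\T$ of Section~\ref{sec:res}.

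Let $\cG\subset\cC$ be the union of the heavy gerbes. Each marking is a Cartier divisor, so it gives a map to $[\mathbb A^1/\Gm]$. Let $\mathbb L_0$ be the relative cotangent complex of $\cC\to\cY\times[\mathbb A^1/\Gm]^k$, using the light markings. Let $\mathbb L$ be that of $\cC\to\cY\times[\mathbb A^1/\Gm]^{k+n}$, using all markings. There is a triangle
\[
\mathbb L(-\cG)\to\mathbb L_0\to f^*L_\cY|_\cG[1].
\]
For the map $\cC\to B\Gm$ given by $H$, the complex $L_{\cC/B\Gm}\otimes H$ is the sheaf $J^1H$ of relative principal parts. Taking $1$-jets gives a map $\jmath:H\to J^1H\to\mathbb L_0\otimes H$. It is linear over the base and carries $H(-\cG)$ to $\mathbb L\otimes H(-\cG)$. Define
\begin{align*}
L&=\cofib\big(R\pi_*H(-\cG)\xrightarrow{\ \jmath\ }R\pi_*(\mathbb L\otimes H(-\cG))\big),\\
L_0&=\cofib\big(R\pi_*H\xrightarrow{\ \jmath\ }R\pi_*(\mathbb L_0\otimes H)\big).
\end{align*}
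They fit into a triangle $F\to L\to L_0$, where $F=\bigoplus_i\ev_i^*(\Omega_{\cY_{h_i}/B\Gm}\otimes\chi)$.

The jet of $f^*W$ is the image of $dW$ under $f^*L_{\cY/B\Gm}\otimes H\to J^1H$. So $\jmath(f^*W)$ is canonically null. The section $f^*W$ with this null-homotopy is a section $b$ of $L_0[-1]$. Its image in $F$ is $s=(\ev_i^*dW)_i$. In other words, $b$ is a null-homotopy of $s$ in $L$.

\begin{lemma}\label{lem:untwisted}
On $q'=q$, the complex $L$ is the pullback of $L_M$, the map $F\to L$ is the differential of the evaluation maps, and $b=d\varpi$. In particular $L$ is admissible.
\end{lemma}
\begin{proof}
We first note that $H^0(\mathfrak M,L_{\mathfrak M})=0$. Indeed, after we add three markings, a one-form restricts to a dense open substack which is smooth, proper and Deligne--Mumford. Its coarse space is birational to a moduli space of stable pointed curves, and these have first Betti number zero.

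Let $M'$ be the stack of maps $\cC\to\cY$ with no condition on $H$. Its cotangent complex is $R\pi_*(\mathbb L\otimes\omega_\cC)$, where $\omega_\cC=\wl(-\cG)$. Relative to the heavy evaluations, it is $R\pi_*(\mathbb L_0\otimes\wl)$. We obtain $M$ from $M'$ by base change along the section $\wl$ of the Picard stack, with its residue trivializations. The differential of this section is a retraction onto $L_{\mathfrak M}$. For the first two claims we must show that it kills the image of $\jmath$.

On $R\pi_*\omega_\cC$, the composite of $\jmath$ and the differential is the Atiyah class of $R\pi_*\omega_\cC$ followed by the trace $R\pi_*\omega_\cC\to\cO[-1]$. It is zero, because the Atiyah class is functorial and vanishes on $\cO$. So on $R\pi_*\wl$ the composite factors through the residues. It is then given by $n$ one-forms on $\mathfrak M$, and these vanish.

Both $b$ and $d\varpi$ are pulled back from the case $\cY=[\mathbb A^1/\Gm]$, whose moduli space is the total space of $R\pi_*\wl$. There we have a triangle $L_{\mathfrak M}[-1]\to L_0[-1]\to R\pi_*\cO$. Both sections lift $1$, and both have weight one under scaling. Their difference therefore comes from $\operatorname{Ext}^{-1}(R\pi_*\wl,L_{\mathfrak M})$. This group is zero for $n>0$, and is $H^0(L_{\mathfrak M})=0$ for $n=0$.

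Finally, Tor-amplitude can be checked at closed points.
\end{proof}

We now extend all classes from $q'=q$ to $M_\T$. Note that $H(-\cG)=\omega_\cC\otimes N^{-1}$.
\begin{itemize}
\item Since $H|_{x_i}=N|_{x_i}^{-1}$, a class $\gamma_i\in\cH^p_{h_i}$ pulls back to the $i$-th factor of $\Dist(F,s)$, twisted by $N|_{x_i}^p$.
\item A marking $x$ is the preimage of $B\Gm\subset[\mathbb A^1/\Gm]$. So $\mathbb L|_x[-1]$ contains the pullback of $L_{\cY\times B\Gm}$ as a summand. The trace of $x\subset\cC$ then gives a map $L_{\cY\times B\Gm}\to L\otimes N|_x$. It extends $\psi_i$ to a section of $L[1]\otimes N|_{x_i}$, and $\eta_j$ to a section of $\Sym^{p_j}(L[1])\otimes N|_{y_j}^{p_j}$.
\item A power of $R$ is pulled back from $\cY\times[\mathbb A^1/\Gm]^{k+n}$. Functoriality of the cotangent complex gives a map $A\to L[1]$. On $q'=q$ it is the differential of $M\to S$.
\end{itemize}
Thus $\gamma$ extends to a class in $\Dist(L,s)\otimes N_\gamma$, where $N_\gamma$ is the product of these powers of fibres of $N$.

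\begin{lemma}\label{lem:det}
There is an isomorphism $\det L\otimes N_\gamma\otimes\cB\cong\det L_{M_\T}$ which is the tautological one on $q'=q$. Off the nodes it is built only from the fibres at $q$ and $q'$.
\end{lemma}
\begin{proof}
Let $\mathsf F$ be the direct image on $C$ of the virtual complex
\[
f^*\mathbb T-\mathbb T_{\cC/[\mathbb A^1/\Gm]^{k+n}} .
\]
By Serre duality,
\[
\det L=\det R\pi_*(\mathsf F\otimes N)^{-1},\qquad\det L_{M_\T}=\det R\pi_*(\mathsf F)^{-1}\otimes\omega_{\T/S}.
\]
Off the nodes, $\mathsf F$ has rank $d-1$ and determinant $f^*K\otimes\wl(\sum y_j-\sum\age(h_i)x_i)$. Comparing $\mathsf F$ and $\mathsf F\otimes N$ with $\mathsf F(-q)$ gives
\[
\det R\pi_*(\mathsf F\otimes N)\otimes\det R\pi_*(\mathsf F)^{-1}=(\det\mathsf F)_{q'/q}\otimes N|_{q'}^{d-1}.
\]
We have $\wl=H\otimes N$. By \eqref{eq:Nq} we have $N|_{q'}^{-2}=H(-\sum x_i)_{q'/q}$. For any marking $x$ we have $N|_x=\cO(x)_{q'/q}$. Substituting these three identities turns the right side into $(R\otimes N)_{q'/q}\otimes N_\gamma$. This is the claim off the nodes.

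All these line bundles and maps are pulled back from a stack of bundles on the curves over $\T$. It classifies the $\Gamma$-bundle and the pullback of the normal bundle of $V\subset V_0$. This stack is smooth over $\T$, hence Cohen--Macaulay. The locus where $q$ is a node has codimension two, so the isomorphism extends uniquely.
\end{proof}

We can now define a linear functional
\[
\mathsf I:H^1(\T,\Sym^mA\otimes\cB)\to\mathbb C,\qquad\mathsf I(\alpha)=\operatorname{tr}_{M_\T}b^*(\gamma\cdot\alpha).
\]
The support is proper, since it is the preimage of the support in \S\ref{ss:int}. The class $[P/\xi]$ is pushed forward from $q'=q$. Lemmas~\ref{lem:kappa} and~\ref{lem:untwisted}, applied with the stack $U$ of Proposition~\ref{prop:compare}, give
\begin{equation}\label{eq:bulk}
\mathsf I([P/\xi])=-\int_M\gamma\cdot\pi_*\prod_{\nu=0}^m\big(c_1(R)+\nu c_1(\omega)\big).
\end{equation}

\subsection{Comparison with the normalization}

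\begin{proposition}\label{prop:nodeterm}
For $y$ as in \eqref{eq:y}, we have $\mathsf I(i_*\Gys(y))=-\frac12\int_{\widetilde M}\gamma\cdot\mathsf W_m$.
\end{proposition}
\begin{proof}
Order the two branches at the node. This is a double cover and accounts for the factor $\frac12$. Let $M^Z$ be the resulting cover of $M_\T\times_\T Z_\T$. Fix the sector $h$ at $x_+$, of order $r$.

\emph{Step 1: the space $M^Z$.} When $q$ is the node, $N$ is trivial on the normalization. Let $1_\pm$ be its trivializations at $x_\pm$. The two formulas for $e$ show that the gluing is
\begin{equation}\label{eq:glue}
e=1_+=t^{-1}1_- .
\end{equation}
So the normalization carries an untwisted quasimap. The residue frames $h_\pm$ of $H$ are glued by $h_+=-t\,h_-$. By (S2) and gluing of twisted curves \cite[\S5]{AGV}, the stack $M^Z$ is the derived preimage, in $\widetilde M\times\operatorname{Spec}\mathbb C[t]/(t-1)^{m+2}$, of the corresponding translate of $\text{graph}_h$.

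\emph{Step 2: two Gysin maps.} On the nodal curve, $\Omega_\cC$ modulo torsion is the direct image of the sheaf of differentials of the normalization. Together with the normalization sequence for $f^*L_\cY\otimes H$, this gives two triangles on $M^Z$:
\[
\cK\to L\to L',\qquad\cK_\Delta\to L_{\widetilde M}\to L' .
\]
Here $\cK$ is the line bundle of \S\ref{ss:node}. The bundle $\cK_\Delta$ is the fibre of $\Omega_{\cY_h/B\Gm}\otimes H$ at the node, embedded in $\ev_+^*\Omega\oplus\ev_-^*\Omega$ using the frames $h_\pm$. It contains $(\ev_+^*dW,\ev_-^*dW)$. The null-homotopies $b$ on $M_\T$ and on $\widetilde M$ have the same image in $L'$, since both are defined by $f^*W$ and $dW$. The two versions of $\gamma$ also have the same image.

Each of $\cK$ and $\cK_\Delta$ is the corresponding conormal bundle tensored with the fibre of $N^{-1}$ at the node. From now on we trivialize this fibre by $1_-$.

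By Lemma~\ref{lem:gysin}(3), the adjoint of $\Gys$ is a constant multiple of the map $g^*$ of the first triangle. Both are extensions of scalars of $\cK[1]\to\Sym(\cK[1])$. The constant is $-r$. Indeed, for $t=1$ the class $\Gys(1)$ restricts to $\psi_++\psi_-$, which is $-r$ times the Chern class of the normal bundle of $\tau=0$. Lemma~\ref{lem:gysin}(1) and transitivity of the trace now turn our integral into $-r$ times an integral over $M^Z$ formed with $L'$.

Next apply Lemma~\ref{lem:gysin} to the second triangle. It turns this into an integral over $\widetilde M$, followed by the residue at $t=1$. The extra insertion is the class of the translated graph defined by $\det\cK_\Delta$. For $t=1$ it is $[\text{graph}_h]$. For general $t$ it is obtained by rescaling the frame $h_+$ by $t$. A class in $\cH^p_h$ has coefficients in $\chi^{-p}$, so it is multiplied by $t^{-p}$. Including the factor $r$, the insertion is therefore
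\begin{equation}\label{eq:diag}
\sum_at^{-p_a}\phi_a\otimes\phi^a,\qquad\phi_a\in\cH^{p_a}_h .
\end{equation}

\emph{Step 3: the determinant lines.} We must compare the isomorphism of Lemma~\ref{lem:det} with the tautological one on $\widetilde M$. Let $q$ move on the branch through $x_+$. Apply Lemma~\ref{lem:det} also to the normalization, with no factors of $N$ at $x_\pm$. Near $x_+$ its line bundle is
\[
\widetilde R=R(-b_0x_+),\qquad b_0=\age(h)+\tfrac{1-d}2 .
\]
For $q\ne x_+$, the section $1$ trivializes $N$ near the node. The two isomorphisms then agree, because both are built from the fibres at $q$ and $q'$. This trivialization of the fibre at the node extends to $q=x_+$ as $1_-$. The locus $q\ne x_+$ is schematically dense in the stack of bundles over the branch. So the agreement persists at $q=x_+$.

At $q=x_+$ the points $q$ and $q'$ coincide on the normalization. There the isomorphism for the normalization is tautological in the regular frame $\tilde e_R=z_+^{b_0}e_R$. Since $(e_R)_{q'/q}=t^{-b_0}(\tilde e_R)_{q'/q}$, the frame $(e_Re)_{q'/q}$ in \eqref{eq:y} contributes $t^{-b_0}$.

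\emph{Step 4: the residue.} The sections $\xi_\pm$, $a$ and the map $\Gys$ were written in the frame $e$. By \eqref{eq:glue}, the sections $\xi_+,\xi_-,a$ are the images of the classes $\psi_+,\ t\psi_-,\ \ev_+^*c_1(T_Y)$ on $\widetilde M$. Passing to the frame $1_-$ in $\Gys$ gives one more factor $t$. With \eqref{eq:diag} and Step~3, the term $(i,j,l)$ of \eqref{eq:y} carries the power
\[
t^{\,l+1-p_a-b_0}=t^{-(\mu_a-l-1/2)}.
\]
Finally,
\[
(-1)^{m+1}(m+1)!\operatorname*{Res}_{t=1}\frac{t^{-x}\,dt}{(t-1)^{m+2}}=x(x+1)\cdots(x+m).
\]
Inserting $(-\log t)^j/j!$ takes the $j$-th Taylor coefficient in $x$, which is $P_{m,j}(x)$. The insertion at the node is thus $\mathsf W_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Apply $\mathsf I$ to Proposition~\ref{prop:res}, and use \eqref{eq:bulk} and Proposition~\ref{prop:nodeterm}.
\end{proof}

\begin{example}
Let the target be a point. Take $g=1$, no heavy markings, two light markings with insertion $1$, and $m=2$. Then $c_1(\omega)=\lambda$ is pulled back from $\overline M_{1,1}$, and $c_1(R)=\frac32\lambda+y_1+y_2$. The first term of \eqref{eq:star} is
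\[
\int\pi_*(y_1+y_2)^3+\frac{15}2\int\lambda\,\pi_*(y_1+y_2)^2=-\frac14+\frac58=\frac38 .
\]
Here $\widetilde M=\mathbb P^1$, both $\psi_\pm$ have degree one, and $\mathsf W_2=-\frac38(\psi_++\psi_-)$. So the second term is $-\frac38$.
\end{example}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}
For $m=-1$, equation \eqref{eq:star} reduces to $\pi_*1=0$. So it holds for all $m\ge-1$. Consider the coefficient of $L_m\mathcal D/\mathcal D$ of type $(g,n|k,\beta)$ with insertion $\gamma$. For the two exceptional types in (S3), the term $\partial_{v_m(0)}$ cancels the last two terms of \eqref{eq:L}, and nothing else contributes. For every other type we show that the coefficient is the negative of the left side of \eqref{eq:star}.

The second-order term of \eqref{eq:L} gives $-\frac12\int_{\widetilde M}\gamma\cdot\mathsf W_m$.

For the first-order terms we compute on the universal curve of $U$. This is allowed by Proposition~\ref{prop:compare}(1) and (S3). Adding a light marking replaces $U$ by its universal curve, merging light markings replaces $U$ by a diagonal, and in both cases $\Th$ pulls back. Put $b_i=k_i+\mu_i+\frac12$. Then
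\[
c_1(R)+\nu c_1(\omega)=c+\big(\tfrac{3-d}2+\nu\big)z-\sum_i(b_i+\nu)x_i-\sum_j(p_j-1)y_j .
\]
The divisor $x_i$ is disjoint from the other markings. We have $zx_i=0$, $x_i^2=-\psi_ix_i$ and $y_j^2=-zy_j$. So the product over $\nu$ equals
\begin{multline}\label{eq:expand}
\sum_{J}\Big(\prod_{j\in J}y_j\Big)z^{-|J|}\sum_{I\subset J}(-1)^{|I|}\Pi_m\Big(c+\sum_{j\in I}(p_j-1)z\Big)\\
-\sum_ix_i\,\frac{\prod_{\nu=0}^m(c+(b_i+\nu)\psi_i)-c^{m+1}}{\psi_i}.
\end{multline}
Multiply by $\gamma$ and integrate. By \eqref{eq:v}, a term with $J\ne\emptyset$ merges the markings in $J$ into one marking with insertion $-v_m(\eta_J)$.

For $J=\emptyset$ we compare with the space having one more light marking, on which $\psi_i=\pi^*\psi_i+x_i$. This term becomes a new light insertion $-v_m(0)$, minus the invariants in which $\gamma_iz^{k_i}$ is replaced by $[\rho^{m+1}\gamma_iz^{k_i-1}]_+$. These corrections combine with the second line of \eqref{eq:expand} to replace $\gamma_iz^{k_i}$ by $-[\ell_m(\gamma_iz^{k_i})]_+$.

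So the first term of \eqref{eq:star} is the negative of the contribution of $\partial_{v_m(\bs)}+\partial_{[\ell_m\bt]_+}$. Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:star}.\qed

\appendix
\section{Comparison of virtual integrals}\label{app}
We prove Proposition~\ref{prop:compare}.

\subsection{The ambient stack}
We follow \cite[\S2]{FK}. Work over the stack of marked twisted curves with a $\Gamma$-bundle $\mathcal P$ and an isomorphism $\mathcal P(\chi)\cong\wl$. It is smooth over $\mathfrak M$. The ample bundle in (S1) gives a resolution $[E^0\to E^1]$ of $R\pi_*\mathcal P(V_0)$ by vector bundles. We can choose it so that $E^0$ surjects onto the invariant parts of the fibres at the heavy markings.

In the total space of $E^0$, the locus where these values lie in $V^s$ is smooth over $\mathfrak M$, and $M$ is locally closed in it. Let $U$ be a Deligne--Mumford open neighbourhood in which $M$ is closed. It need not be separated. This is harmless, because a trace depends only on infinitesimal neighbourhoods of its proper support.

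\subsection{The Thom class}
Let $B^\vee=L_{M/U}[-1]$ be the conormal bundle, with its map $\partial:B^\vee\to\Omega_U|_M$. Then $d\varpi$ is a section $b$ of $B^\vee$ with $\partial b=s$.

On the total space of $B^\vee$, with tautological section $p$, consider the complex $(\Omega_U^\bullet,-\partial p\wedge)$. Its differential vanishes on the zero section. So the trace of the zero section, applied to $1$, gives a class $\delta_0$ supported there, with coefficients in $\det B$. Pull $\delta_0$ back by $b$ and apply the trace of $M\subset U$. The result is $\Th$. Each step commutes with pullback in $U$ and with direct sums of bundles $B$.

The image of $\gamma$ in $\Dist(L_M,s)$ is $\gamma\wedge\delta_0$, viewed in the Koszul complex of $s-\partial p$. Restricting to $p=b$ and taking the trace gives $\int_M\gamma=\int_U\gamma\cdot\Th$. This proves (1).

Suppose $M$ is the zero locus of a section of a bundle $B$ on $U$, and $\varpi=0$. Then $\Th$ is the localized Euler class. Indeed, by naturality we may take $M$ to be the zero section in the total space of $B$, where $\int_M$ is ordinary integration.

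For (3), let $B$ have rank $e$. Both classes are pulled back from $[(\mathbb C^e\oplus\mathbb C^{e\vee})/GL_e]$, with the pairing as potential. As usual, $BGL_e$ may be approximated by Grassmannians. Filtering by forms from the base shows that the twisted cohomology is free of rank one over the domain $H^*(BGL_e)$. Both classes restrict to $c_e(B)\ne0$ at the origin. So restriction is injective and the classes agree.

\subsection{Narrow insertions}
In the situation of (2), $\varpi$ is a class in $H^{-1}(M,\cO)$, and $b:B\to\cO$ is the usual cosection. The sectors involved are proper. A central $\Gm\subset\Gamma$ on which $\chi$ is nontrivial acts on $M$, fixes $\gamma$, and rescales $\varpi$. So $\int_M\gamma$ is unchanged when $\varpi$ is rescaled.

Let $\mathrm{Def}\to\mathbb A^1_\lambda$ be the derived deformation of $M\subset U$ to the normal bundle \cite{KR}. The class $\varpi$ defines a map of pairs $(M,U)\to(0,\mathbb A^1)$. By functoriality we get a function $\varphi$ on $\mathrm{Def}$ with $\lambda\varphi=0$, and a null-homotopy of $\varphi$ on $M\times\mathbb A^1$. On the special fibre, $\varphi$ is the linear function $b$ on $B$.

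Pull these data back to a resolution of the classical deformation space, where $\varphi=0$. The support of the resulting Thom class is proper over $\mathbb A^1$. So the integral of $\gamma\cdot\Th$ over the fibres is a regular function of $\lambda$. For $\lambda\ne0$ the data are $(M\subset U,\varpi/\lambda)$, so the function is constant. Hence
\[
\int_M\gamma=\sum_\alpha n_\alpha\int_{U_\alpha}\gamma\cdot\Th ,
\]
where $\sum n_\alpha U_\alpha$ is the special fibre, with smooth components. This cycle pushes forward to the normal cone of $M$ in $B$.

On $U_\alpha$ the data are the tautological section $v$ of $B$ and the cosection $b$, with $b(v)=0$. If $b=0$ on $U_\alpha$, then $\Th$ is the localized Euler class of $v$. Otherwise, after blowing up, $b$ is a surjection $B\to\cO(-E)$ for a divisor $E$, and $v$ lies in its kernel $B'$. Deform the extension to the split one. As above, the integral does not change. Then $\Th$ is the product of the localized Euler class of $(B',v)$ and the Thom class of $(\cO(-E),0,b)$.

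The last class is $-[E]$. To see this, pass to the universal case $[\mathbb A^1/\Gm]$. There the cohomology of degree two supported at the origin is spanned by the class of the origin, and $\Th$ restricts to $c_1(\cO(-E))$.

These two cases are the definition of the localized Gysin map of \cite[\S2]{KL}, applied to the normal cone. If $W=0$, only the first case occurs and we obtain the class of \cite{BF}. This proves (2).\qed

\end{document}
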